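\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\TV}{TV}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\mathrm{err}}
\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}\xspace}
\newcommand{\CONGEST}{\ensuremath{\mathsf{CONGEST}}\xspace}

\title{Fast Distributed Edge Coloring\\ Beyond the Square-Root Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized \LOCAL algorithm that edge colors any $n$-node graph of maximum degree $\Delta$ with $\Delta+\poly\log\Delta$ colors in $\poly(\log\Delta,\log\log n)$ rounds. Earlier algorithms with this runtime use $\Delta+\tilde O(\sqrt\Delta)$ colors, the natural limit of the nibble method. Earlier algorithms that color general graphs with fewer colors take time polynomial in $\Delta$ and $\log n$. For multigraphs of multiplicity $\mu$ we use $\Delta+\mu\poly\log\Delta$ colors, which matches the additive term of Vizing's theorem up to a polylogarithmic factor.

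The main tool is a local procedure that cancels the random fluctuations of a flow. It reduces the relative degree errors of a nibble from about $1/\sqrt\Delta$ to about $1/\Delta$, with no assumption on the girth, expansion or growth of the graph.
\end{abstract}

\section{Introduction}

By Vizing's theorem \cite{Viz}, the edges of a simple graph of maximum degree $\Delta$ can be colored with $\Delta+1$ colors. How many more colors does a network need if it has to find the coloring quickly? Call the number of colors minus $\Delta$ the \emph{surplus}.

Halld\'orsson, Maus and Nolin \cite{HMN} used vertex splitting to reach surplus $\eps\Delta$ in $\poly\log\log n$ rounds, and Davies \cite{Dav} concurrently reached $o(\Delta)$. Both had to work around the lack of a fast algorithm for the Lov\'asz Local Lemma (LLL). Such an algorithm is now known \cite{FGHMN}. Together with the nibble of Chang, He, Li, Pettie and Uitto \cite{CHLPU}, it gives surplus $\tilde O(\sqrt\Delta)$ in $\poly(\log\Delta,\log\log n)$ rounds. A better LLL algorithm does not take this approach further, because $\sqrt\Delta$ is the standard deviation of the quantities that the nibble has to control. Smaller surpluses have been obtained with augmenting chains \cite{SV,Ber,Chr,BD}, at a cost of $\poly(\Delta,\log n)$ rounds, which is exponentially more in both parameters. Is this slowdown the price of going below $\sqrt\Delta$?

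We show that it is not. The \emph{multiplicity} $\mu$ of a loopless multigraph is the largest number of edges joining two vertices, so simple graphs have $\mu=1$.

\begin{theorem}[Edge coloring]\label{thm:color}
There are a constant $C$ and a randomized \LOCAL algorithm that, w.h.p., edge colors any $n$-node multigraph of maximum degree $\Delta\ge2$ and multiplicity $\mu$ with $\Delta+O(\mu\log^C\Delta)$ colors in $\poly(\log\Delta,\log\log n)$ rounds.
\end{theorem}

For $\Delta\le\poly\log n$, the hard range in \cite{HMN,Dav}, the runtime is $\poly\log\log n$. Any algorithm with at most $2\Delta-2$ colors needs $\Omega(\log_\Delta\log n)$ rounds \cite{CHLPU}. An odd clique with all edges repeated $\mu$ times needs surplus $\mu$, so the surplus is optimal up to the polylogarithmic factor.

The second application concerns a single color class, and its runtime does not depend on $n$.

\begin{theorem}[Near-perfect matching]\label{thm:match}
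There is a $\poly\log\Delta$-round randomized \LOCAL algorithm that finds, in any $\Delta$-regular multigraph of multiplicity $\mu$, a matching that misses each vertex with probability $O(\mu\log^C\Delta/\Delta)$.
\end{theorem}

Khoury, Purohit, Schild and Wang \cite{KPSW} match all but an $\eps$ fraction of a regular graph in $O(\log(1/\eps))$ rounds when $\Delta\ge\poly(1/\eps)$. Theorem~\ref{thm:match} reaches $\eps=\tilde O(1/\Delta)$, and odd cliques show that $\eps<1/(\Delta+1)$ is impossible.

\subsection{Contributions on Flow Repair and Splitting}

Both theorems rest on a statement about flows. Take a fractional perfect matching with weights at most $1/D$ and perturb it at random, for instance by sampling vertices or edges and rescaling. The weighted degrees are then off by about $1/\sqrt D$. Theorem~\ref{thm:repair} shows that in $\poly\log\Delta$ rounds one can change every weight by a small fraction of itself so that the degrees are off by only $\poly\log\Delta/D$. We call this \emph{repairing} the perturbation.

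Grouping the colors of Theorem~\ref{thm:color} also gives a sharp edge splitting. For every $k$, the edges of a simple graph can be split in the same time into $k$ parts of maximum degree at most $\lceil(\Delta+O(\log^C\Delta))/k\rceil$. This is at most $\Delta/k+2$ once $k$ exceeds a polylogarithm of $\Delta$. The splitting of \cite{HMN} gives $(1+\eps)\Delta/k$.

\subsection{Challenges to Passing the Square Root}

The following example indicates that the barrier is not an artifact of the analysis. Let the graph consist of nearly complete bipartite pieces with $\Delta$ vertices per side, and let $\Delta^2/\poly\log\Delta$ edges leave each side of each piece. If these edges pick colors essentially independently, the two sides of a piece use a given color a number of times that differs by $\tilde\Omega(\sqrt\Delta)$. That many vertices of the piece must then miss the color, however its inside is colored. Summing over the colors gives surplus $\tilde\Omega(\sqrt\Delta)$.

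One therefore has to control how much of each color crosses each sparse cut. Repeated averaging over neighbors is too slow, since the conductance of such a cut can be polynomially small in $\Delta$. A network decomposition gives regions that can be handled centrally, but their diameter is logarithmic in $n$.

Corrections are also awkward to combine with a nibble. A nibble step deletes edges, and a correction computed in the old graph may need these edges. A correction computed in the new graph, on the other hand, is not independent of the noise that it should cancel.

\subsection{Our Methods in a Nutshell}

\paragraph{Repair.}
We find disjoint expanders of small diameter, called \emph{pods}, such that a short random walk either enters a pod or spreads over very many vertices. We push the degree errors along this walk. Errors that spread cancel each other. Errors that collect in a pod are sent back over the connections that produced them, if these are wide enough. The remaining connections form a graph on the pods with small edge weights, where a few averaging steps leave a polylogarithmic error per pod. A pod has about $D$ vertices or more, and they share this error.

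\paragraph{A soft nibble.}
An edge that tries a color does not receive it at once. It gets a \emph{stake} of $1/2$, which performs a fair random walk towards $0$ or $1$, while the weights of its competitors shrink or recover accordingly. In one step no weight changes by more than a constant factor. Hence the repair computed in the old network can be applied to the new one.

\subsection{Further Related Work}

\paragraph{Edge coloring.}
The distributed nibble is due to Dubhashi, Grable and Panconesi \cite{DGP}, and was extended in \cite{EPS,CHLPU}. Su and Vu \cite{SV} reached $\Delta+2$ colors and Bernshteyn \cite{Ber} reached $\Delta+1$, with improvements in \cite{Chr,BD}. Recent work treats $\Delta+1$ colors in \CONGEST \cite{BNN} and in bipartite graphs \cite{BBN}. We do not reach $\Delta+1$ colors. Unlike \cite{HMN}, we use large messages, and we make no attempt to optimize exponents.

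\paragraph{Techniques.}
Nibbles guided by fractional matchings go back to Kahn \cite{Kah}, and martingale rescaling of matching probabilities is used in online edge coloring \cite{BSVW}. Improving regularity by small weight shifts resembles the regularity boosting of \cite{GKLO}. Rounding by random walks is standard in discrepancy theory \cite{Ban}. Our pods combine correlated sampling \cite{KT}, the charging argument for expander decompositions \cite{KVV}, the entropy method for random walks \cite{BDKY}, and the spectral-profile bound on heat kernels \cite{GMT}.

\subsection{Outline}

Section~\ref{sec:prelim} fixes the model and notation. Section~\ref{sec:pods} constructs the pods and Section~\ref{sec:repair} proves the repair theorem. Section~\ref{sec:nibble} presents the soft nibble. Section~\ref{sec:app} derives Theorems~\ref{thm:color} and~\ref{thm:match}.

\section{Model, Lov\'asz Local Lemma, and Notation}\label{sec:prelim}

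\paragraph{\LOCAL model.}
Nodes have unique identifiers and know $n$, $\Delta$ and $\mu$. They communicate in synchronous rounds, with no limit on message size or computation. Ties are broken by identifiers.

Any multigraph of maximum degree at most $\Delta$ can be \emph{padded} to a $\Delta$-regular one. Take $2\Delta$ copies of it, and join the copies of each vertex $v$ by a simple $(\Delta-\deg v)$-regular bipartite graph. The multiplicity stays at most $\mu$, and each node can simulate its copies.

\paragraph{Distributed Lov\'asz Local Lemma.}
An instance consists of bad events defined on independent variables. Two events are adjacent in the dependency graph if they share a variable.

\begin{theorem}[{\cite[Theorem 1.1]{FGHMN}}]\label{thm:lll}
Consider $N$ events of probability at most $p$ with dependency degree at most $d\ge2$, where $pd^{1000}<1$. For any constant $c$, an assignment avoiding all events can be found in $\poly\log\log N$ \LOCAL rounds with probability at least $1-N^{-c}$.
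\end{theorem}

\paragraph{Parameters.}
In Sections~\ref{sec:pods}--\ref{sec:nibble}, $\Delta$ exceeds a large constant $\Delta_0$. We set
\[
\ell=\lceil\log_2\Delta\rceil,\qquad L=\ell^{c_0}.
\]
We write $\poly(\ell)$ for quantities bounded by a power of $\ell$ that \emph{does not depend on $c_0$}. The integer $c_0$ is chosen last, so that $L$ is much larger than each of the finitely many such quantities below.

\paragraph{Concentration bounds.}
For a random variable $X$ let $\|X\|=(\E|X|^L)^{1/L}$. This is a norm, and Markov's inequality gives
\begin{equation}\label{eq:markov}
\Pr\bigl[|X|>3\|X\|\bigr]\le e^{-L}.
\end{equation}
By McDiarmid's inequality, a function $F$ of independent variables with differences $b_i$ satisfies $\|F-\E F\|=O(\sqrt{L\sum_ib_i^2})$. Freedman's inequality \cite{Fre} concerns a martingale $M$ that starts at $0$ and has increments bounded by $b$ and predictable variance $V$. It states that $\Pr[|M|\ge a,\ V\le v]\le2\exp(-a^2/(2v+2ab))$.

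\section{Warm-Up: Computing Pods}\label{sec:pods}

\begin{definition}
A \emph{network} is a loopless multigraph with conductances $c_e>0$, in which each edge is \emph{light} or \emph{heavy}. The \emph{mass} $m_v$ of a vertex is the total conductance of its light edges. For $1\le D\le\Delta$, the network is \emph{$D$-thin} if
\begin{itemize}
\item[(N1)] every vertex $v$ has at most $\Delta$ light edges, and $\Delta^{-400}\le m_v\le2$;
\item[(N2)] the light edges between any $u$ and $v$ have total conductance at most $m_um_v/D$;
\item[(N3)] the heavy edges at any $v$ have total conductance at most $2m_v$.
\end{itemize}
\end{definition}

Heavy edges play no role in this section. Let $m(S)=\sum_{v\in S}m_v$, and let $c(S,S')$ be the light conductance between disjoint sets $S$ and $S'$. The \emph{lazy walk} has transition probabilities $P(u,u)=1/2$ and $P(u,v)=c(u,v)/(2m_u)$. It is reversible with respect to $m$.

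For a parameter $\phi\in(0,1)$, a \emph{pod} is a set $C$ of at least two vertices with
\begin{equation}\label{eq:pod}
c(S,C\setminus S)\ge\phi\min\{m(S),m(C\setminus S)\}\qquad\text{for all }S\subseteq C.
\end{equation}
Taking for $S$ a vertex of least mass in $C$ and using (N2) gives
\begin{equation}\label{eq:podmass}
m(C)\ge\phi D.
\end{equation}
Given disjoint pods, the vertices in no pod are \emph{free}. Let $Q$ be the matrix $P$ with the rows and columns of all non-free vertices set to zero.

\begin{lemma}\label{lem:pods}
There are $T,1/\phi\le\poly(\ell)$ and a $\poly(\ell)$-round randomized algorithm that computes disjoint pods in a $D$-thin network. Each pod has weak diameter $\poly(\ell)$ and at most $2^{\poly(\ell)}$ vertices, and every vertex $y$ satisfies
\[
\E\Bigl[\max_vQ^T(y,v)\Bigr]\le\Delta^{-500}.
\]
\end{lemma}

\paragraph{Algorithm.}
Let $K=\Delta^{1002}$ and $T_0=\lceil10^6\ln(K\Delta^{400})\rceil$. A light edge $uv$ is \emph{close} if $P^t(u,\cdot)$ and $P^t(v,\cdot)$ have total variation distance at most $1/2$ for some $0\le t<T_0$.

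For a given $t$ we form a random partition as follows. Every vertex $x$ draws a Poisson process of points (height, time) in $[0,1]\times[0,\infty)$. A point of $x$ is eligible for $v$ if its height is below $P^t(v,x)$. Vertex $v$ joins the \emph{cluster} of the owner of its earliest eligible point. Every cluster lies within $T_0$ light hops of its owner. If the two distributions have distance at most $1/2$, then $u$ and $v$ pick the same point with probability
\[
\frac{\sum_x\min\{P^t(u,x),P^t(v,x)\}}{\sum_x\max\{P^t(u,x),P^t(v,x)\}}\ge\frac13 .
\]
We draw $1000\ell$ independent partitions for each $t<T_0$, which is $J=O(\ell^2)$ in total. A vertex is \emph{unlucky} if one of its close edges lies inside no cluster. This has probability at most $\Delta(2/3)^{1000\ell}\le\Delta^{-502}$.

Set $\phi=1/(10J\log_2(K\Delta^{400}))$ and process the partitions one after another. Each cluster repeatedly selects a pod among its currently free vertices, until these contain no pod.

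\begin{claim}\label{cl:sse}
Let $\eps_0=1/(100T_0)$. Every set $S$ of free, lucky vertices with $m(S)\le K$ satisfies $c(S,V\setminus S)\ge\eps_0m(S)$.
\end{claim}

\begin{proof}
We first bound the conductance of the close edges inside $S$. The intersection of $S$ with a cluster contains no pod. We can therefore split it recursively into single vertices along cuts that violate \eqref{eq:pod}. Charge each cut to its side of smaller mass, at rate $\phi$ per unit of mass. A vertex is charged at most $\log_2(K\Delta^{400})$ times. Every close edge inside $S$ lies in a cluster of one of the $J$ partitions, so these edges have total conductance at most $m(S)/10$.

Suppose that the claim fails for $S$. Let $X_0,X_1,\dots$ be the lazy walk that stays put whenever it would leave $S$, started from its stationary distribution $m/m(S)$. Let $\hat P$ be its transition matrix. The mutual informations $I_t=I(X_0;X_t)$ satisfy $0\le I_t\le\ln|S|\le\ln(K\Delta^{400})$. Stationarity and the Markov property give
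\[
I_t-I_{t+1}=I(X_1;X_{t+1}\mid X_0)=\E\,\mathrm{KL}\bigl(\hat P^t(X_1,\cdot)\,\big\|\,\hat P^{t+1}(X_0,\cdot)\bigr).
\]
For some $t<T_0$ this is at most $10^{-6}$. By Pinsker's inequality,
\[
\E\TV\bigl(\hat P^t(X_1,\cdot),\hat P^{t+1}(X_0,\cdot)\bigr)\le0.001 .
\]
Given $X_0$, we have $X_1=X_0$ with probability at least $1/2$. So the same bound holds with $X_0$ in place of $X_1$ and $0.002$ in place of $0.001$.

Each step tries to leave $S$ with probability at most $\eps_0/2$. Coupling the two walks gives $\E\TV(\hat P^t(X_i,\cdot),P^t(X_i,\cdot))\le0.005$ for $i=0,1$. Altogether,
\[
\E\TV\bigl(P^t(X_0,\cdot),P^t(X_1,\cdot)\bigr)\le0.013 .
\]
The first step uses a light edge $e$ inside $S$ with probability $c_e/m(S)$. Hence the light edges inside $S$ that are not close have total conductance at most $0.026\,m(S)$, and all light edges inside $S$ have at most $0.126\,m(S)$. But they have at least $(1-\eps_0)m(S)/2$, a contradiction.
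\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pods}]
The bounds on runtime, diameter and size are immediate. Let $Q_0$ be the restriction of $P$ to the free, lucky vertices, and let $f_t(v)=Q_0^t(y,v)/m_v$. Then $\sum_vm_vf_t(v)\le1$. Write
\[
|f|^2=\sum_vm_vf(v)^2,\qquad \mathcal E(f)=\frac12\sum_{e=uv\text{ light}}c_e(f(u)-f(v))^2 .
\]
The operator $Q_0$ is self-adjoint with spectrum in $[0,1]$, so $|f_{t+1}|^2\le|f_t|^2-\mathcal E(f_t)$.

The function $g=\max\{f_t-1/K,0\}$ has support of mass at most $K$, and $|g|^2\ge|f_t|^2-2/K$. If $y$ is free and lucky, Claim~\ref{cl:sse} applies to every subset of this support. Cheeger's inequality then gives $\mathcal E(f_t)\ge\mathcal E(g)\ge\eps_0^2|g|^2/4$. Consequently, for some $T=O(\ell/\eps_0^2)$,
\[
|f_T|^2\le2/K+(1-\eps_0^2/4)^T\Delta^{400}\le3/K .
\]
Thus $Q_0^T(y,v)\le\sqrt{6/K}$ for all $v$, which also holds trivially for all other $y$. Finally, $Q^T(y,v)-Q_0^T(y,v)$ is at most the probability that the lazy walk from $y$ meets an unlucky vertex within $T$ steps. The expectation of this probability is at most $(T+1)\Delta^{-502}$.
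\end{proof}

\section{Flow Repair in \LOCAL}\label{sec:repair}

Every edge gives two opposite \emph{arcs}, each with the conductance of the edge. A \emph{flow} $\xi$ is a function on arcs that changes sign when an arc is reversed. Its divergence $\dv\xi(v)$ is its sum over the arcs leaving $v$. For a set $Y$ of arcs, $\xi(Y)$ and $c(Y)$ denote sums over $Y$.

\begin{theorem}[Repair]\label{thm:repair}
There is a deterministic $\poly(\ell)$-round algorithm that, given a $D$-thin network and a flow $\xi$, computes a flow $f$ with the following property. Suppose that the network is fixed and that $\xi$ is random, with
\begin{itemize}
\item[(H1)] $\|\xi(Y)\|\le L^2\sqrt{c(Y)+1}$ for every fixed set $Y$ of arcs, and
\item[(H2)] $\|\dv\xi(v)\|\le L^{-4}m_v$ for every vertex $v$.
\end{itemize}
Then $\|f_a\|\le L^{-3}c_a$ for every arc $a$, and $\|\dv(\xi-f)(v)\|\le L^9m_v/D$ for every vertex $v$.
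\end{theorem}

We use (H1) in the following form. For a fixed function $g$ from arcs to $[0,b]$,
\begin{equation}\label{eq:test}
\Bigl\|\sum_ag_a\xi_a\Bigr\|\le\int_0^b\bigl\|\xi(\{g>t\})\bigr\|\,dt\le L^2\Bigl(\sqrt{b\textstyle\sum_ac_ag_a}+b\Bigr).
\end{equation}
The last step is the Cauchy--Schwarz inequality.

We fix an outcome $C_1,C_2,\dots$ of Lemma~\ref{lem:pods} and construct a flow $f^0+f^1+f^2$. The output $f$ is the \emph{expectation} of this flow over the choice of pods, which each node can compute from its neighborhood. By the triangle inequality, it suffices to prove the two bounds on average over the pods. Norms always refer to the randomness of $\xi$.

\subsection{Pushing Errors into Pods}

The \emph{stopped walk} from $v$ is the lazy walk, stopped on its first visit to a pod (possibly at time $0$) or at time $T$. Its \emph{type} is $i$ if it ends in $C_i$, and $\infty$ if it ends at a free vertex. Let $h_i(v)$ be the probability of type $i$. Stationarity of $m$ gives the following \emph{load bound}. If walks of total weight at most $m_v$ start at each $v$, then weight at most $Tc_e$ crosses a light edge $e$, and weight at most $(T+1)m_y$ ends at a vertex $y$. In particular,
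\begin{equation}\label{eq:hit}
\sum_vm_vh_i(v)\le(T+1)\,m(C_i).
\end{equation}

The flow $f^0$ sends the amount $\dv\xi(v)$ from each $v$ along the stopped walk, in expectation over the walk. By (H2) and the load bound,
\begin{equation}\label{eq:f0}
\|f^0_a\|\le TL^{-4}c_a,\qquad \|\dv(\xi-f^0)(v)\|\le(T+1)L^{-4}m_v .
\end{equation}
For an arc $a$ from $u$ to $v$ and types $i,j$, let $p_{ij}(a)=h_i(u)h_j(v)$. These numbers sum to $1$ over all pairs $(i,j)$. Define
\[
W_{ij}=\sum_ac_a\,p_{ij}(a),\qquad \eta_{ij}=\sum_a\xi_a\,p_{ij}(a).
\]
Then $W_{ij}=W_{ji}$ and $\eta_{ij}=-\eta_{ji}$. We ignore pairs with $W_{ij}=0$. The divergence that remains in pod $C_i$ is
\begin{equation}\label{eq:podsum}
\sum_{y\in C_i}\dv(\xi-f^0)(y)=\sum_vh_i(v)\dv\xi(v)=\sum_{j\ne i}\eta_{ij}.
\end{equation}

\subsection{Balancing the Pods}

Let $\Lambda=L^{12}$ and $s_i=m(C_i)/(\phi D)$. By \eqref{eq:podmass}, $s_i\ge1$. A pair of distinct pods is \emph{wide} if $W_{ij}\ge\Lambda$, and a pair $\{i,\infty\}$ is wide if $W_{i\infty}\ge\Lambda s_i$. The other pairs of distinct types are \emph{narrow}.

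\begin{lemma}\label{lem:balance}
In $\poly(\ell)$ rounds one can compute numbers $\theta_{ij}=-\theta_{ji}$ for distinct types, such that $\theta_{ij}=\eta_{ij}$ on wide pairs, $\theta_{i\infty}=0$ on narrow pairs, and
\[
\|\theta_{ij}\|\le\poly(\ell)L^{-4}W_{ij},\qquad
\Bigl\|\sum_{j\ne i}(\eta_{ij}-\theta_{ij})\Bigr\|\le\poly(\ell)L^8s_i\quad\text{for every pod }i.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:test}, $\|\eta_{ij}\|\le L^2(\sqrt{W_{ij}}+1)$. This is at most $2L^{-4}W_{ij}$ for a wide pair, and at most $2L^8s_i$ for a narrow pair $\{i,\infty\}$.

It remains to treat the graph formed by the narrow pairs of pods. Let $M_i=\sum_jW_{ij}$ and $B_i=\sum_j\eta_{ij}$, where $j$ ranges over the neighbors of $i$ in this graph. For coefficients $g_i\in[0,b]$, apply \eqref{eq:test} to the function $\sum_{i,j}g_ip_{ij}$, summed over adjacent $i,j$. This gives
\begin{equation}\label{eq:testpods}
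\Bigl\|\sum_ig_iB_i\Bigr\|\le L^2\Bigl(\sqrt{b\textstyle\sum_ig_iM_i}+b\Bigr).
\end{equation}
Call $i$ \emph{busy} if $M_i\ge\Lambda$. Then $\|B_i\|\le2L^{-4}M_i$ if $i$ is busy, and $\|B_i\|\le2L^8$ otherwise.

Every busy pod $i$ sends the amount $B_i$ along a random walk on this graph. From a pod $j$ the walk moves to $j'$ with probability $W_{jj'}/M_j$, and it continues from there only if $M_{j'}>2M_j$. Let $\theta$ be the expected flow. By \eqref{eq:hit} and (N3), $M_j\le2^{\poly(\ell)}$, so the walk takes at most $H=\poly(\ell)$ steps. Adjacent pods are within distance $2T+1$ of each other, which gives the runtime. The measure $M$ is stationary for the walk without stopping. Hence $\|\theta_{ij}\|\le4HL^{-4}W_{ij}$.

The amount that ends at a pod $y$ is $\sum_ig_iB_i$, where $g_i$ is the probability that the walk from a busy pod $i$ ends at $y$, and $g_i=0$ for the other pods. The last step of such a walk leaves a pod $j$ with $M_j\ge M_y/2$. Since $W_{jy}<\Lambda$, a union bound over the steps gives $g_i\le\min\{1,2H\Lambda/M_y\}$. By stationarity, $\sum_ig_iM_i\le HM_y$. So \eqref{eq:testpods} bounds the norm of this amount by $L^2(H\sqrt{2\Lambda}+1)=O(HL^8)$. A pod that is not busy also keeps its own $B_y$. Adding these terms and the term for $\{y,\infty\}$ proves the lemma.
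\end{proof}

We now realize $\theta$ in the network. For an arc $a$ from $u$ to $v$, take independent stopped walks from $u$ and from $v$. Let $\pi_a$ be the unit flow that follows the first walk backwards, then $a$, then the second walk. For $i\ne j$ put
\[
\Phi_{ij}=\sum_ac_a\,\E\bigl[\pi_a\cdot\mathbf 1\{\text{the walks have types }i\text{ and }j\text{, respectively}\}\bigr].
\]
This flow moves the amount $W_{ij}$ from the vertices of type $i$ to those of type $j$, where the vertices of type $\infty$ are the free ones. Also $\Phi_{ji}=-\Phi_{ij}$. Define, with a sum over unordered pairs,
\[
f^1=\sum_{\{i,j\}}\frac{\theta_{ij}}{W_{ij}}\,\Phi_{ij},\qquad r=\dv(\xi-f^0-f^1).
\]
The arcs leaving a vertex $v$ have total conductance at most $3m_v$. So the load bound gives $\sum_{i\ne j}|\Phi_{ij}(a)|=O(T)c_a$ and $\sum_{i\ne j}|\dv\Phi_{ij}(v)|=O(T)m_v$. With \eqref{eq:f0}, \eqref{eq:podsum} and Lemma~\ref{lem:balance} we obtain
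\begin{equation}\label{eq:f1}
\|f^1_a\|\le\poly(\ell)L^{-4}c_a,\quad
\|r(v)\|\le\poly(\ell)L^{-4}m_v,\quad
\|r(C_i)\|\le\poly(\ell)L^8\frac{m(C_i)}D .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:repair}}

\paragraph{Vertices in pods.}
For a pod $C$ let $\kappa=\max_{v\in C}|r(v)|/m_v$. Since $|C|^{1/L}\le2$, \eqref{eq:f1} gives $\|\kappa\|\le\poly(\ell)L^{-4}$. The demands $r(v)-m_v\,r(C)/m(C)$ sum to zero over $C$ and are at most $2\kappa m_v$ in absolute value. By \eqref{eq:pod} and the max-flow min-cut theorem, they are the divergence of a flow $f^2$ inside $C$ with $|f^2_a|\le2\kappa c_a/\phi$. Each pod computes such a flow.

It follows that $\|f^0_a+f^1_a+f^2_a\|\le\poly(\ell)L^{-4}c_a\le L^{-3}c_a$. The divergence left at $v\in C$ is $m_v\,r(C)/m(C)$. By \eqref{eq:f1}, its norm is at most $L^9m_v/D$.

\paragraph{Free vertices.}
Let $y$ be free, and put $q=\max_vQ^T(y,v)$ and $g(v)=Q^T(v,y)$. By reversibility and (N1), $g\le\Delta^{400}qm_y$ and $\sum_vm_vg(v)\le m_y$. The divergence left at $y$ is
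\[
r(y)=\sum_{a=(u,v)}g(u)\,\xi_a-\sum_{j:\,\{\infty,j\}\text{ wide}}\beta_j\,\eta_{\infty j},
\qquad
\beta_j=\frac1{W_{\infty j}}\sum_{a=(u,v)}c_a\,g(u)h_j(v).
\]
A wide pair has $W_{\infty j}\ge m(C_j)/\Delta$. Hence \eqref{eq:hit} gives $\beta_j\le3(T+1)\Delta^{401}qm_y\le\Delta^{402}qm_y$. Moreover, $\sum_j\beta_jW_{\infty j}\le\sum_{a=(u,v)}c_ag(u)\le3m_y$.

Thus both sums in $r(y)$ have the form $\sum_aG_a\xi_a$ with $0\le G\le\Delta^{402}qm_y$ and $\sum_ac_aG_a\le3m_y$. For the second sum, $G=\sum_j\beta_jp_{\infty j}$. By \eqref{eq:test},
\[
\|r(y)\|\le2L^2m_y\bigl(\sqrt{3\Delta^{402}q}+\Delta^{402}q\bigr).
\]
By Lemma~\ref{lem:pods} and Jensen's inequality, this contributes at most $L^2m_y\Delta^{-40}$ to the average over the pods. The outcomes in which $y$ lies in a pod contribute at most $\poly(\ell)L^8m_y/D$. The sum is at most $L^9m_y/D$.

All steps take $\poly(\ell)$ rounds, since $L$ enters only through the threshold $\Lambda$.\qed

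\medskip
For matchings we need an unsigned version. For a function $\zeta$ on edges, let $\zeta(v)$ be its sum over the edges at $v$.

\begin{corollary}\label{cor:repair}
Let $\zeta$ be a random function on the edges of a $D$-thin network. Suppose that $\|\zeta(Y)\|=O(L)\sqrt{c(Y)+1}$ for every edge set $Y$, and $\|\zeta(v)\|\le L^{-4}m_v$ for every $v$. Then in $\poly(\ell)$ rounds one can compute a function $f$ on the edges with $\|f_e\|\le L^{-3}c_e$ and $\|\zeta(v)-f(v)\|\le L^9m_v/D$.
\end{corollary}

\begin{proof}
The bipartite double cover replaces each edge $e=uv$ by $u^+v^-$ and $v^+u^-$. It is again $D$-thin. Send the flow $\zeta_e$ along both copies, from $+$ to $-$. The divergence at $v^\pm$ is $\pm\zeta(v)$, which gives (H2). Any set of arcs splits into four sets, each having a single direction and containing at most one copy of each edge. This gives (H1). Apply Theorem~\ref{thm:repair}, and let $f_e$ be the average of the resulting flow, from $+$ to $-$, over the two copies of $e$.
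\end{proof}

\section{The Soft Nibble}\label{sec:nibble}

In this section we use a fraction of the palette almost perfectly.

\begin{lemma}\label{lem:epoch}
Let $G$ be $\Delta$-regular with multiplicity at most $\mu$, where $\Delta\ge\mu L^{22}$, and let $k=\lfloor\Delta/L\rfloor$. There is a randomized algorithm with $R=\poly(\ell)$ rounds that always outputs a proper partial edge coloring with $k$ colors, and treats the colors symmetrically. Each vertex, with probability at least $1-e^{-L/2}$, is incident to all but $\mu L^{20}$ of the colors.
\end{lemma}

\subsection{The Algorithm}

A \emph{slot} is a pair $(v,\alpha)$ of a vertex and a color. A \emph{resource} is a slot or an edge, and it is \emph{live} until a colored edge uses it. An \emph{item} is a pair $(e,\alpha)$ of an edge $e=uv$ and a color. We identify it with its three resources $(u,\alpha)$, $(v,\alpha)$ and $e$. Two items are \emph{parallel} if they have the same slots. Items that are not parallel share at most one resource.

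We maintain a set of \emph{live items} $h$ with weights $w_h>0$. Let $w(r)$ be the weight of the live items that contain the resource $r$, and $w(r,r')$ the weight of those that contain both $r$ and $r'$. During a phase there are also pairwise disjoint items called \emph{candidates}. Each candidate $g$ has a \emph{stake} $x_g\in(0,1)$. For a resource $r$, an item $h$ and a live slot $s$, define
\[
z_r=\begin{cases}1-x_g&\text{if $r$ belongs to a candidate }g,\\1&\text{otherwise,}\end{cases}
\qquad Z_h=\prod_{r\in h}z_r,\qquad \err_s=w(s)-z_s .
\]
Thus $\err_s$ measures how far the weights and the stake at $s$ are from summing to $1$.

Let $\gamma=e^{-2}/2$. We keep a global parameter $\lambda$ and write $D=\lambda\Delta/\mu$. Initially $\lambda=1$, and all items are live with weight $1/\Delta$. We run \emph{phases} as long as $D>L^{20}$. A phase consists of an opening step, $200\ell$ betting steps, and a closing. Each step is a random move to tentative values, marked by primes, followed by a correction. Expectations refer to the current move.

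\paragraph{Opening move.}
Activate each live item $h$ independently with probability $w_h$. The candidates are the activated items that share no resource with another activated item. Put $x'_h=1/2$ for candidates and $x'_h=0$ otherwise. For all live items put
\[
w'_h=(w_h-\E x'_h)\,\frac{Z'_h}{\E Z'_h},\qquad \zeta_h=w'_h+x'_h-w_h .
\]
After the correction of this step, the candidates and the items parallel to them cease to be live items, and $\lambda$ is multiplied by $1-\gamma$. The candidates keep their stakes.

\paragraph{Betting move.}
Each candidate $g$ has $c_g=\min\{x_g,1-x_g\}$ and draws an independent uniform sign $\sigma_g$. Its stake moves by $c_g/2$, so that the smaller of $x_g$ and $1-x_g$ is multiplied by $1+\sigma_g/2$ (use $x_g$ in case of a tie). For live items $h$ and candidates $g$ put
\[
w'_h=w_h\,\frac{Z'_h}{Z_h},\qquad \zeta_h=w'_h-w_h,\qquad \zeta_g=x'_g-x_g .
\]

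In both moves $\E\zeta=0$. For a betting move this holds because a live item shares at most one resource with each candidate, so the factors of $Z'_h$ are independent. In both moves $z'_r/z_r\in[1/2,3/2]$.

\paragraph{Correction.}
For each color, form a network on the live slots of that color, using the values from \emph{before} the move. Each live item $h$ of that color is a light edge of conductance $c_h=w_h$. In a betting step, each candidate $g$ of that color is a heavy edge of conductance $c_g$.
\begin{enumerate}
\item \emph{Repair.} Apply Corollary~\ref{cor:repair} to $\zeta$. Subtract the resulting $f$ from $w'$ on light edges and from $x'$ on heavy edges.
\item \emph{Rescale old errors.} For each live slot let $y_s=(z'_s/\E z'_s-1)\,\err_s/w(s)$. Add $w_h(y_s+y_t)$ to the weight of each live item $h$ with slots $s$ and $t$.
\end{enumerate}
The second operation makes an old error shrink together with $z_s$, so that it stays small relative to $z_s$.

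\paragraph{Closing.}
A candidate $(e,\alpha)$ \emph{wins} if its stake exceeds $\Delta^{-4}$, and then $e$ gets color $\alpha$. The resources of the winners, and all items containing them, cease to be live. All stakes are discarded.

\medskip
There are $O(\ell)$ phases, so the runtime is $R=\poly(\ell)$. If an operation is undefined, a node uses a fixed default value. At the end we uncolor all edges that are in conflict. Neither provision is needed as long as the following invariants hold.

\begin{itemize}
\item[(I1)] $Z_h/(2\lambda\Delta)\le w_h\le2Z_h/(\lambda\Delta)$ for every live item $h$.
\item[(I2)] $|\err_s|\le L^{11}z_s/D$ for every live slot $s$.
\item[(I3)] Between phases, every vertex has at most $2\lambda k$ live slots.
\end{itemize}
We always have $D\ge L^{20}/2$, and at most $\mu$ items contain two given resources. Hence the invariants imply, for $r\ne r'$,
\begin{equation}\label{eq:basic}
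w(r,r')\le\frac{2z_rz_{r'}}D,\qquad w(s)=(1\pm2L^{-9})z_s .
\end{equation}
At the start of a phase they also give $w(e)\le2\lambda k\cdot2/(\lambda\Delta)\le4/L$ for every edge $e$.

\subsection{Analysis of One Move}

In this subsection we fix a state that satisfies the invariants.

\begin{lemma}\label{lem:means}
In an opening move, every live item $h$ and live slot $s$ satisfy, up to factors $1\pm O(1/L)$,
\[
\E x'_h=\gamma w_h,\qquad \E z'_s=1-\gamma,\qquad \E Z'_h=(1-\gamma)^2 .
\]
\end{lemma}

\begin{proof}
Let $\Gamma(h)$ be the set of other live items that meet $h$. It has weight $2\pm O(1/L)$. So $h$ becomes a candidate with probability
\[
q_h=w_h\prod_{g\in\Gamma(h)}(1-w_g)=(1\pm O(1/L))\,2\gamma w_h .
\]
This gives the first two estimates.

Let $h$ have slots $s,t$ and edge $e$. The edge belongs to a candidate with probability at most $4/L$. It therefore suffices to show that the events ``$s$ belongs to a candidate'' and ``$t$ belongs to a candidate'' have covariance $O(1/D)$. For disjoint items $g\ni s$ and $g'\ni t$, the set $\Gamma(g)\cap\Gamma(g')$ has weight $O(1/D)$ by \eqref{eq:basic}. So both are candidates with probability $(1+O(1/D))q_gq_{g'}$. Again by \eqref{eq:basic}, the intersecting pairs have $\sum q_gq_{g'}=O(1/D)$, and the items containing both slots have weight $O(1/D)$. The bound on the covariance follows.
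\end{proof}

\begin{lemma}\label{lem:conc}
The following hold for either kind of move.
\begin{itemize}
\item[(a)] Let $F$ be a function of the values $z'_r$, where switching $z'_r$ between its possible values changes $F$ by at most $b_r\le b$. Then $\|F-\E F\|=O(L)\sqrt{b\sum_rb_r}$.
\item[(b)] Let $Y$ be a set of live items (opening move) or of candidates (betting move). Then $\|x'(Y)-\E x'(Y)\|=O(L)\sqrt{c(Y)+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
For a betting move both parts follow from McDiarmid's inequality. A sign affects three values $z'_r$, each value depends on at most one sign, and the sign of $g$ changes $x'_g$ by $c_g\le1$.

For an opening move, consider a function $F$ of the set of candidates that changes by at most $a_g\le1$ when $g$ is added or removed. Let $M=\sum_gw_ga_g$. We show that
\begin{equation}\label{eq:open}
\|F-\E F\|=O(L)\sqrt{M+1}.
\end{equation}
Let $A_g$ indicate that $g$ is activated. Activating $h$ adds at most the candidate $h$, and removes at most three candidates, all in $\Gamma(h)$. So it changes $F$ by at most
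\[
\min\Bigl\{4,\ a_h+\sum_{g\in\Gamma(h)}A_ga_g\Bigr\}.
\]
Expose the activations one at a time. The Doob martingale of $F$ has increments at most $4$. The conditional expectation of $A_g$ is always at most $A_g+w_g$, and every $\Gamma(g)$ has weight at most $3$. Hence the predictable variance is at most
\[
4\sum_hw_h\Bigl(a_h+\sum_{g\in\Gamma(h)}(A_g+w_g)a_g\Bigr)\le16M+12\sum_gA_ga_g .
\]
For $t\ge1$, a Chernoff bound shows that this is $O(M+t)$ with probability at least $1-e^{-t}$. By Freedman's inequality, $|F-\E F|=O(\sqrt{tM}+t)$ with probability at least $1-3e^{-t}$. Integrating gives \eqref{eq:open}.

Part (b) is the case $a_g=\mathbf 1\{g\in Y\}$. For (a), scale $F$ so that $\max_rb_r=1/3$ and take $a_g=\sum_{r\in g}b_r$. Then $M+1=O(\sum_rb_r)$.
\end{proof}

\begin{lemma}\label{lem:hyp}
In the network of each color, $\zeta$ satisfies the two norm bounds required by Corollary~\ref{cor:repair}.
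\end{lemma}

\begin{proof}
Let $Y$ be a set of edges of the network. Since $\E\zeta=0$, the value $\zeta(Y)$ is the sum of the deviations of $w'(Y)$ and $x'(Y)$ from their means. For $w'(Y)$ use Lemma~\ref{lem:conc}(a), where $b_r$ is a constant times the weight of the live items in $Y$ that contain $r$. Then $b_r=O(1)$ and $\sum_rb_r=O(c(Y))$. For $x'(Y)$ use part (b). This proves the first bound.

A slot $s$ has mass $w(s)$. Write $w'(s)=(z'_s/z_s)X$, where $X$ is a function of the values $z'_r$ with $r\ne s$. Its differences are $O(w(r,s))=O(z_s/D)$, and they sum to $O(z_s)$. So $\|X-\E X\|=O(Lz_s/\sqrt D)=O(L^{-9})z_s$. We have
\[
\zeta(s)=(w'(s)-z'_s)-(w(s)-z_s)=\frac{z'_s}{z_s}(X-z_s)-\err_s .
\]
The left side has mean zero and $z'_s/z_s\in[1/2,3/2]$. Therefore $|\E X-z_s|=O(|\err_s|+\|X-\E X\|)$. Hence $\|\zeta(s)\|=O(L^{-9})z_s\le L^{-4}w(s)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:epoch}}

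The output at a vertex depends only on its $R$-hop view. We replace $G$ by a padding of the ball of radius $R+1$ around that vertex, and may thus assume that $G$ has at most $\Delta^{R+4}$ vertices.

We show by induction that the invariants hold throughout. The argument uses at most $\Delta^{R+8}$ estimates. Each fails with probability at most $e^{-L}$, given that the earlier ones hold. All but one kind are applications of \eqref{eq:markov}. So all of them hold with probability at least $1-e^{-L/2}$.

\paragraph{The repair applies.}
As long as the repairs satisfy \eqref{eq:rep} below, a betting step multiplies $c_g$ by at least $0.49$. So $z_s\ge\frac12\cdot0.49^{200\ell}\ge\Delta^{-300}$, which gives (N1). Condition (N2) holds with parameter $D/3$ by \eqref{eq:basic}. Condition (N3) holds because a slot $s$ lies in at most one candidate $g$, and $c_g\le z_s$. By Lemma~\ref{lem:hyp}, Corollary~\ref{cor:repair} and \eqref{eq:markov},
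\begin{equation}\label{eq:rep}
|f_h|\le L^{-2}c_h\ \text{ on all edges of the network},\qquad |\zeta(s)-f(s)|\le L^{10}z_s/D .
\end{equation}
Also $|y_s|=O(L^{-9})$. So a correction changes each weight and each $z_r$ by a factor $1\pm O(L^{-2})$.

\paragraph{Invariant (I1).}
Consider the ratio $\lambda\Delta w_h/Z_h$, which starts at $1$. By Lemma~\ref{lem:means}, an opening move together with the update of $\lambda$ changes it by a factor $1\pm O(1/L)$. A betting move leaves it unchanged. A correction changes it by a factor $1\pm O(L^{-2})$, and a closing by $1\pm O(\Delta^{-4})$. There are $O(\ell^2)$ steps, so the ratio stays in $[1/2,2]$.

\paragraph{Invariant (I2).}
Let $\rho=\max_s|\err_s|/z_s$ before a step. After the correction, the error at $s$ is
\[
\frac{z'_s}{\E z'_s}\,\err_s+\bigl(\zeta(s)-f(s)\bigr)+\sum_{t\ne s}w(s,t)\,y_t ,
\]
where $t$ ranges over slots. The last sum has mean zero. As a function of the values $z'_t$, it has differences $O(\rho z_s/D)$ that sum to $O(\rho z_s)$. By Lemma~\ref{lem:conc}(a) and \eqref{eq:markov}, it is at most $\rho z_s/L$ in absolute value.

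In a betting step $\E z'_s=z_s$. In an opening step $z_s=1$ and $\E z'_s=(1\pm O(1/L))(1-\gamma)$, while $D$ shrinks by the factor $1-\gamma$. Removing a candidate and its parallel items from the live items changes $w(s)$ by $O(1/D)$. In both cases, the step replaces $D\rho$ by at most
\[
(1+O(1/L))\,D\rho+O(L^{10}).
\]

Now consider a closing. The final value of $c_g$ is at most $\prod(1+\sigma_g/2)$, with the product taken over the betting steps. Here the initial value $1/2$ absorbs the corrections. Call $g$ \emph{slow} if this product exceeds $\Delta^{-4}$. Given the set of candidates, these events are independent. Since $\E\sqrt{1+\sigma_g/2}<0.97$, each has probability at most $\Delta^2\cdot0.97^{200\ell}\le\Delta^{-6}$. At most $3\Delta$ candidates meet the live items at a slot $s$. With probability at least $1-(3\Delta^{-5})^L\ge1-e^{-L}$, at most $L$ of them are slow.

Suppose that $s$ stays live. By \eqref{eq:basic}, a slow winner removes weight $O(1/D)$ from $s$. Any other winner has $z_r\le\Delta^{-4}$ on its resources, and removes weight $O(\Delta^{-4})$. The value $z_s$ changes by at most $\Delta^{-4}$. So the closing increases $D\rho$ by $O(L)$.

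Initially $\rho=0$. Hence $D\rho=O(\ell^2L^{10})\le L^{11}$ throughout.

\paragraph{Invariant (I3).}
Let a vertex have $M$ live slots at the start of a phase, and consider the total stake at these slots. By Lemmas~\ref{lem:means} and~\ref{lem:conc}(b), it is at least $\gamma M-O(M/L+L\sqrt{M+1})$ after the opening step. By Lemma~\ref{lem:conc}(b) and \eqref{eq:rep}, each betting step changes it by $O(L\sqrt{M+1}+M/L^2)$. The number of winners at the vertex is at least the final total stake minus $M\Delta^{-4}$. So the number of live slots after the phase is at most
\[
(1-\gamma+O(1/L))\,M+O\bigl(L^2\sqrt{M+1}\bigr).
\]
We have $M\le2\lambda k$ and $\lambda k\ge L^{18}$, so the last term is $O(\lambda k/L)$. Thus $M/(\lambda k)$ grows by $O(1/L)$ per phase. It starts at $1$, and so it stays below $2$.

\paragraph{Conclusion.}
Winners are disjoint and use only live resources, so the coloring is proper. A slot $(v,\alpha)$ that is no longer live has an edge of color $\alpha$ at $v$. At the end $D\le L^{20}$, and (I3) leaves at most $2\lambda k\le2\mu D/L\le\mu L^{20}$ live slots at each vertex.\qed

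\section{Applications: Edge Coloring and Matching}\label{sec:app}

\begin{proof}[Proof of Theorem~\ref{thm:color}]
We work in epochs, each with its own colors. Let $\Delta$ bound the maximum degree of the uncolored edges, and define $\ell$, $L$ and $k$ from $\Delta$. Suppose that $\Delta\ge\max\{\Delta_0,\mu L^{22}\}$. Pad the uncolored graph to be $\Delta$-regular.

Form an LLL instance whose variables are the random choices of the algorithm of Lemma~\ref{lem:epoch}. On a fixed graph only finitely many activation probabilities can occur, so the variables can be taken to be finite. The bad event of a vertex is that it misses more than $\mu L^{20}$ of the $k$ colors. It has probability at most $e^{-L/2}$, and the dependency degree is at most $d=\Delta^{2R+3}$. Since $\ln d=\poly(\ell)$, we have $e^{-L/2}d^{1000}<1$.

One round on the dependency graph takes $O(R)$ rounds in the network. By Theorem~\ref{thm:lll}, we find good random choices in $\poly(\log\Delta,\log\log n)$ rounds. Running the algorithm with these choices uses $k$ colors and lowers the degree bound to
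\[
\Delta-k+\mu L^{20}\le\Bigl(1-\frac1{3L}\Bigr)\Delta .
\]

From now on let $\Delta$, $\ell$ and $L$ denote the initial values. After $O(L\ell)$ epochs the condition on the degree bound fails. In each epoch, the number of colors used exceeds the drop in the degree bound by at most $\mu L^{20}$. So the epochs use at most $\Delta+O(\mu L^{21}\ell)$ colors in total.

The remaining edges have maximum degree $O(\mu L^{22})$. We color them with $O(\mu L^{22})$ new colors by vertex coloring their line graph. For this we use that an $N$-node graph of maximum degree $d$ can be colored with $d+1$ colors in $\poly\log\log N$ rounds, w.h.p.\ \cite{CLP,RG}. A union bound over the epochs completes the proof, with $C=22c_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:match}]
If $\Delta<\max\{\Delta_0,\mu L^{22}\}$, the empty matching suffices. Otherwise run the algorithm of Lemma~\ref{lem:epoch} and output the first color class. By the symmetry of the colors, a vertex misses this class with probability at most $\mu L^{20}/k+e^{-L/2}=O(\mu L^{21}/\Delta)$.
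\end{proof}

\end{document}
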